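\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{On the Grothendieck rigidity of cubulated hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A homomorphism from a cubulated hyperbolic group to a finitely generated, residually finite group is an isomorphism as soon as it induces an isomorphism of profinite completions. It follows that a system of equations over such a group has a solution if it has a unique solution in every finite group.
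\end{abstract}

Grothendieck rigidity concerns how much of a homomorphism $u:G\to\Lambda$ can be recovered from the induced map $\hat u:\wh G\to\wh\Lambda$ of profinite completions. If $G$ and $\Lambda$ are finitely generated and residually finite and $\hat u$ is an isomorphism, then $u$ is injective, and the inclusion $G\leq\Lambda$ is called a \emph{Grothendieck pair}. The name comes from the following question \cite{groth}.

\begin{question}[Grothendieck]\label{qu: Grothendieck}
If $G\leq\Lambda$ is a Grothendieck pair of finitely presented groups, must $G$ equal $\Lambda$?
\end{question}

In this generality the answer is `no'. Platonov and Tavgen' found a proper pair of finitely generated groups in which $\Lambda$ is a product of two free groups \cite{pt}, and Bridson and Grunewald found finitely presented pairs in which $\Lambda$ is a product of two hyperbolic groups \cite{bg}. See \cite{ff} for some recent constructions.

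Positive answers are known when one of the two groups is restricted. Restrictions on $\Lambda$ are the better understood. For example, there are no proper pairs if the finitely generated subgroups of $\Lambda$ are separable, or if $\Lambda$ is a 3-manifold group \cite{lr,hsun}. It is harder to use a restriction on $G$, because it says so little about $\Lambda$. Following Jaikin-Zapirain and Lubotzky \cite{jl}, we call $G$ \emph{left Grothendieck rigid}, or just \emph{left rigid}, if $G=\Lambda$ for every Grothendieck pair $G\leq\Lambda$. Here $\Lambda$ need not be finitely presented. Even for free groups, left rigidity is a recent theorem of Jaikin-Zapirain \cite{jaikin}. Further examples, and a number of open problems, can be found in \cite{jl}.

A hyperbolic group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Examples include the fundamental groups of closed hyperbolic 3-manifolds \cite{bw} and of closed arithmetic hyperbolic manifolds of simplest type \cite{bhw}, as well as finitely presented $C'(1/6)$ groups \cite{wise_sc} and hyperbolic free-by-cyclic groups \cite{hagenwise}. Our main result answers Question \ref{qu: Grothendieck} whenever the smaller group belongs to this class.

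\begin{theorem}\label{thm: main}
Let $G$ be a cubulated hyperbolic group, and let $\Lambda$ be finitely generated and residually finite. If $u:G\to\Lambda$ induces an isomorphism $\wh G\to\wh\Lambda$, then $u$ is an isomorphism.
\end{theorem}

The proof uses the two mechanisms behind Wilton's recognition of surface groups among limit groups \cite{wilton}. A virtual retraction persists in the profinite completion, and goodness allows a cohomological argument of Serre to be run there. For us, retractions show that $\Lambda$ adds nothing to the vertex groups of a hierarchy for $G$, and goodness provides acylindrical actions of $\Lambda$ on trees. The remaining task is to bound the translation distances of $\Lambda$ in those trees. Jaikin-Zapirain's theorem for free groups is an input to the argument, and we do not reprove it.

We write $\ol H$ for the closure of $H$ in a profinite completion. A subgroup $H\leq G$ is a \emph{virtual retract} if it is a retract of a finite-index subgroup of $G$ that contains it. A group is \emph{virtually special} if it has a subgroup of finite index of the form $\pi_1X$, where $X$ is a compact special cube complex with two-sided hyperplanes. We shall use the following results.
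\begin{itemize}
\item Cubulated hyperbolic groups are virtually special \cite{agol}.
\item If $X$ is as above and $\pi_1X$ is hyperbolic, then every quasiconvex subgroup of $\pi_1X$ is a virtual retract, and is separable \cite{hw}.
\item A virtually special hyperbolic group $G$ is conjugacy separable. It is also \emph{good}: $H^*(\wh G,M)\cong H^*(G,M)$ for every finite module $M$ \cite{mz}. In particular, if $G$ is torsion-free, then $\wh G$ has finite cohomological dimension and so is torsion-free too.
\item Finitely generated free groups are left rigid \cite{jaikin}.
\end{itemize}

Let $G$ be finitely generated and residually finite. An \emph{envelope} of $G$ is a finitely generated group $\Lambda$ with $G\leq\Lambda\leq\wh G$, such that any two homomorphisms from $\Lambda$ to a finite group that agree on $G$ are equal. The last condition says that every homomorphism from $\Lambda$ to a finite group is the restriction of a continuous one on $\wh G$, or in other words that $\wh G\to\wh\Lambda$ is an isomorphism. So $G$ is left rigid if and only if it is its only envelope. The first two parts of the next lemma are formal, in the spirit of \cite{groth,jl}.

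\begin{lemma}\label{lem: envelopes}
Let $\Lambda$ be an envelope of $G$.
\begin{enumerate}[(i)]
\item If $f:G\to H$ is a homomorphism to a finitely generated, residually finite group, then $\langle H,\hat f(\Lambda)\rangle$ is an envelope of $H$. In particular, if $H$ is left rigid then $\hat f(\Lambda)\leq H$.
\item If $G_0$ has finite index in $G$, then $\Lambda_0=\Lambda\cap\ol{G_0}$ is an envelope of $G_0$, and $\Lambda=G\Lambda_0$. In particular, if $G_0$ is left rigid then so is $G$.
\item If $H$ is a left rigid virtual retract of $G$, then $\Lambda\cap\ol H=H$.
\end{enumerate}
\end{lemma}
\begin{proof}
If two homomorphisms from $\langle H,\hat f(\Lambda)\rangle$ to a finite group agree on $H$, then their compositions with $\hat f|_\Lambda$ agree on $G$, hence on $\Lambda$. This proves (i). In (ii), $\Lambda_0$ has finite index in $\Lambda$, so it is finitely generated and its completion is its closure $\ol{G_0}=\wh{G_0}$ in $\wh\Lambda=\wh G$. The equality $\Lambda=G\Lambda_0$ follows from $\wh G=G\,\ol{G_0}$.

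For (iii), let $r:G_0\to H$ be a retraction from a subgroup of finite index. It extends to a continuous retraction
\[
\hat r:\ol{G_0}\to\ol H\cong\wh H\,,
\]
and $\hat r(\Lambda_0)\leq H$ by (i) and (ii). Every element of $\Lambda\cap\ol H$ lies in $\Lambda_0$ and is fixed by $\hat r$, so it lies in $H$.
\end{proof}

In particular, finitely generated virtually free groups are left rigid. Next, we observe that an envelope has no splittings relative to $G$ of certain kinds.

\begin{lemma}\label{lem: no splitting}
Let $\Lambda$ be an envelope of $G$.
\begin{enumerate}[(i)]
\item No non-trivial residually finite quotient of $\Lambda$ kills $G$. In particular, $G$ is not contained in a proper free factor of $\Lambda$.
\item Let $E\leq\Lambda$ be an abelian subgroup which is trivial or contains an element with abelian centraliser. Then $\Lambda$ has no non-trivial splitting over $E$ in which $G$ is elliptic.
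\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the definition, since free factors of $\Lambda$ are residually finite. It implies (ii) when $E$ is trivial. It also implies (ii) for HNN extensions, which map onto $\Z$ killing the vertex group.

So suppose that $\Lambda=\Lambda_1*_E\Lambda_2$ with $G\leq\Lambda_1$ and $E\neq\Lambda_2$, and that $z\in E$ has abelian centraliser. Consider the automorphism of $\Lambda$ which is the identity on $\Lambda_1$ and conjugation by $z$ on $\Lambda_2$. It fixes $G$ pointwise and $\Lambda$ is residually finite, so it is the identity. Hence $\Lambda_2$ centralises $z$, and is abelian. But then killing $\Lambda_1$ maps $\Lambda$ onto the non-trivial finitely generated abelian group $\Lambda_2/E$, contradicting (i).
\end{proof}

This leads to a compactness principle. The analysis of the limiting tree in its proof follows Sela \cite{sela}. Dahmani and Guirardel applied limiting arguments of this kind to Dehn fillings in \cite{dg}.

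\begin{proposition}\label{prop: bounded}
Let $\Lambda$ be a torsion-free envelope of $G$. For each $n$, let $\phi_n:\Lambda\to L_n$ be a homomorphism to a group that acts on a simplicial tree $T_n$ with a base vertex $o_n$. Suppose that:
\begin{enumerate}[(a)]
\item no non-trivial element of $L_n$ fixes two distinct edges of $T_n$;
\item if $\lambda\neq 1$ then $\phi_n(\lambda)\neq 1$ for all sufficiently large $n$;
\item the sequence $d(o_n,\phi_n(g)o_n)$ is bounded for each $g\in G$.
\end{enumerate}
Then the sequence $d(o_n,\phi_n(\lambda)o_n)$ is bounded for each $\lambda\in\Lambda$.
\end{proposition}
\begin{proof}
If $G$ is abelian then so is $\Lambda$, and $\Lambda=G$ by Lemma \ref{lem: no splitting}(i). So assume that $G$ is non-abelian. Let $D_n$ be the largest distance that $o_n$ is moved by an element of a fixed finite generating set for $\Lambda$. Suppose, after passing to a subsequence, that $D_n\to\infty$. Rescale $T_n$ by $1/D_n$ and take a limit along a non-principal ultrafilter. We obtain an action of $\Lambda$ on an $\R$-tree $T_\infty$, with a base point $o$ that is fixed by $G$ but not by $\Lambda$. Below, `almost all' and $o(D_n)$ refer to the ultrafilter.

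Call $z\in\Lambda$ \emph{loxodromic} if $\phi_n(z)$ is hyperbolic on $T_n$ for almost all $n$. Any element that is hyperbolic on $T_\infty$ is loxodromic. The centraliser of a hyperbolic element of $L_n$ acts on its axis by translations, and this action is faithful by (a). Therefore, by (b), loxodromic elements have abelian centralisers in $\Lambda$.

Suppose that $z\neq1$ fixes an arc $I\subseteq T_\infty$, which is the limit of segments $I_n\subseteq T_n$. Then $\phi_n(z)$ moves the ends of $I_n$ a distance $o(D_n)$. If it were elliptic it would fix a long subsegment, contrary to (a) and (b). So $z$ is loxodromic, $\phi_n(z)$ has translation length $o(D_n)$, and its axis contains all of $I_n$ apart from end segments of length $o(D_n)$. This has four consequences.
\begin{itemize}
\item Tripod stabilisers are trivial, since an axis is a line.
\item Arc stabilisers are abelian. Indeed, if $z$ and $z'$ fix $I$ then $\phi_n([z,z'])$ fixes the middle third of $I_n$.
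\item If the stabiliser of $I$ is non-trivial, then it equals the stabiliser of each subarc. Indeed, if $z\neq 1$ fixes $I$ and $z'\neq1$ fixes a subarc, then they commute. So $\phi_n(z')$ has the same axis as $\phi_n(z)$, and its translation length is $o(D_n)$.
\item No element $y$ reverses an arc. Otherwise $y^2\neq1$ would fix the arc. Then $\phi_n(y)$ would translate the axis of $\phi_n(y^2)$ by $o(D_n)$, and $y$ would fix the arc too.
\end{itemize}
If $\Lambda$ fixed a point $p$, then $G$ would fix the arc $[o,p]$ and so be abelian. Hence we may replace $T_\infty$ by its minimal $\Lambda$-invariant subtree, in which $G$ still fixes a point.

We now apply Guirardel's structure theorem, in its relative form \cite[Theorem 5.1]{guirardel}. It applies to a non-trivial minimal action of a finitely generated group $\Lambda$ that has the first and third properties above, and in which a finitely generated subgroup $G$ fixes a point. It asserts that either $\Lambda$ splits over the trivial group relative to $G$, or $T_\infty$ decomposes as a graph of actions whose non-degenerate vertex trees are simplicial, axial or of surface type. The first alternative is excluded by Lemma \ref{lem: no splitting}. In the second, $\Lambda$ is the fundamental group of a finite bipartite graph of groups. Its vertex groups are the stabilisers $\Lambda_Y$ of the vertex trees $Y$ and the stabilisers of the points at which these trees meet. Each edge group at $\Lambda_Y$ fixes a point of $Y$. The group $G$ is conjugate into a vertex group, and if this is $\Lambda_Y$ then it fixes a point of $Y$. We choose one vertex tree $Y$, and rule out each type in turn.

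If $Y$ is simplicial, choose a subarc of one of its edges that contains no branch point of $T_\infty$. The translates of a generic point of this subarc are dual to a splitting of $\Lambda$ over the stabiliser $E$ of the subarc, in which $G$ is elliptic. The splitting is non-trivial by minimality. The group $E$ is abelian and its non-trivial elements are loxodromic, contradicting Lemma \ref{lem: no splitting}(ii).

If $Y$ is axial, then it is a line, and the image of $\Lambda_Y$ in its isometry group is finitely generated and has dense orbits. There are no reflections, so the image is a non-trivial free abelian group, and every point stabiliser maps trivially to it. This map extends over $\Lambda$, by killing the other vertex groups and the stable letters. The extension kills $G$, contradicting Lemma \ref{lem: no splitting}(i).

If $Y$ is of surface type, then $\Lambda_Y$ acts faithfully on $Y$, because tripod stabilisers are trivial. Being torsion-free, $\Lambda_Y$ is the fundamental group of a compact surface, and $Y$ is dual to an arational measured foliation. Its non-trivial point stabilisers are peripheral. An essential, non-peripheral, two-sided simple closed curve $z$ on the surface therefore induces a non-trivial splitting of $\Lambda$ over $\langle z\rangle$ in which $G$ is elliptic. Since $z$ is hyperbolic on $Y$, this contradicts Lemma \ref{lem: no splitting}(ii).
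\end{proof}

To apply the proposition we need some trees. Let $G$ be finitely generated and residually finite, and suppose that it is the fundamental group of a finite graph of groups $\G$. Choose a maximal subtree, so that the vertex and edge groups become subgroups of $G$. Replacing them by their closures in $\wh G$ gives a graph of \emph{abstract} groups. We write $G^\sharp$ for its fundamental group and $T^\sharp$ for its Bass--Serre tree.

If $U\lhd G$ has finite index, we can instead replace the vertex and edge groups by their images in $G/U$. This gives a graph of finite groups, whose fundamental group $V_U$ is virtually free. The map $G\to G/U$ factors through an epimorphism $G\to V_U$, and the natural map $G^\sharp\to V_U$ agrees with the composition $G^\sharp\to\wh G\to\wh{V_U}$. A reduced word in $G^\sharp$ remains reduced in $V_U$ when $U$ is small enough, and $V_U$ is residually finite. So $G^\sharp\to\wh G$ is injective, and we regard $G^\sharp$ as a subgroup of $\wh G$.

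Let $S\subseteq\wh G$ consist of the closures of the vertex groups, together with the stable letters and their inverses. Each product set $S^m$ is compact, and $G^\sharp=\bigcup_mS^m$. We shall twice use the fact that, in any graph of groups, an element that moves the base vertex of the tree a distance at most $d$ is a product of at most $2d+1$ vertex-group elements and stable letters (or their inverses).

By a \emph{cofinal chain} in $G$ we mean a descending sequence of finite-index normal subgroups $U_n$ with $\bigcap_n\ol{U_n}=1$.

\begin{lemma}\label{lem: finite edges}
If $G$ is a virtually special hyperbolic group and the edge groups of $\G$ are finite, then every envelope $\Lambda$ of $G$ is contained in $G^\sharp$.
\end{lemma}
\begin{proof}
Let $G_0$ be a torsion-free subgroup of finite index. The vertex groups of its induced splitting are conjugate in $G$ into those of $\G$, so $G_0^\sharp\leq G^\sharp$. By Lemma \ref{lem: envelopes}(ii), we may therefore assume that $G$ is torsion-free. Then the edge groups are trivial, and $\Lambda$ is torsion-free.

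Choose a cofinal chain $(U_n)$. Since $V_{U_n}$ is left rigid, Lemma \ref{lem: envelopes}(i) shows that $\wh G\to\wh{V_{U_n}}$ restricts to a homomorphism $\phi_n:\Lambda\to V_{U_n}$. Let $T_n$ be the Bass--Serre tree of $V_{U_n}$. Its edge stabilisers are trivial, the kernel of $\phi_n$ lies in $\ol{U_n}$, and the Bass--Serre tree of $\G$ maps equivariantly and simplicially to $T_n$. So Proposition \ref{prop: bounded} applies. It shows that, for each $\lambda\in\Lambda$, there is an $m$ such that $\lambda\in S^m\ol{U_n}$ for all $n$. Since $S^m$ is compact, $\lambda\in S^m$.
\end{proof}

We shall reduce a malnormal splitting to a splitting over a finite group by Dehn filling. For Proposition \ref{prop: bounded} to remain applicable, the filled edge group must be malnormal in the profinite completion, and this is where goodness enters. The next proof combines the excision argument of Petrosyan and Sun \cite{ps} with Serre's argument for locating finite subgroups \cite{hueb}. Minasyan and Zalesskii used goodness in a similar way in \cite{mz}.

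\begin{lemma}\label{lem: filling}
Let $X$ be a compact special cube complex with $G=\pi_1X$ hyperbolic, let $C\leq G$ be malnormal and quasiconvex, and let $(U_n)$ be a cofinal chain in $G$. Set $G_n=G/\ncl{C\cap U_n}$. For all sufficiently large $n$, the group $G_n$ is hyperbolic and virtually special, and the finite image $C_n$ of $C$ is malnormal in $\wh{G_n}$.
\end{lemma}
\begin{proof}
Write $N=C\cap U_n$ and $K=\ncl{N}$. Since $K\leq U_n$, we have $C_n=C/N$. Finite-index subgroups of $C$ are separable in $G$, so $N$ lies in any given one of them for large $n$. We can therefore apply two theorems about sufficiently deep fillings along a malnormal quasiconvex subgroup. By Wise's malnormal special quotient theorem \cite{wise_qch,agm}, $G_n$ is hyperbolic and virtually special. By the Cohen--Lyndon property \cite{bsun}, $K$ is the free product of the subgroups $tNt^{-1}$, where $t$ runs over a suitable left transversal for $CK$ in $G$.

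Attach a $K(C_n,1)$ to a $K(G,1)$ along a $K(C,1)$, using a double mapping cylinder. The resulting space has fundamental group $G_n$. Its universal cover is obtained from a $K(K,1)$ by attaching a contractible space along a $K(tNt^{-1},1)$ for each $t$, so it is acyclic by the Mayer--Vietoris sequence. Hence the space is aspherical. By excision, restriction $H^k(G_n,M)\to H^k(C_n,M)$ is an isomorphism for every $G_n$-module $M$ and every $k\geq\mathrm{cd}(G)+2$. Fix such a $k$. Since $G_n$ is good, restriction
\begin{equation}\label{eq: res}
H^k(\wh{G_n},M)\to H^k(C_n,M)
\end{equation}
is an isomorphism for finite $M$, and hence for discrete $\wh{G_n}$-modules that are unions of finite ones.

Suppose that $C_n\cap x^{-1}C_nx\neq1$ for some $x\in\wh{G_n}\smallsetminus C_n$, and choose an element $c$ of prime order $p$ in this intersection. Let $M$ be the module of locally constant $\F_p$-valued functions on $\Omega=\wh{G_n}/\langle c\rangle$. By Shapiro's lemma, the left side of \eqref{eq: res} is $H^k(\langle c\rangle,\F_p)\cong\F_p$.

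On the other hand, the points $\langle c\rangle$ and $x\langle c\rangle$ of $\Omega$ lie in distinct $C_n$-orbits, and each has a stabiliser of order $p$ in $C_n$. As $C_n$ is finite, these two orbits have disjoint, invariant, clopen neighbourhoods that retract equivariantly onto them. So the functions on the union of the two orbits form a direct summand of $M$ as a $C_n$-module. By Shapiro's lemma again, the right side of \eqref{eq: res} has dimension at least two. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
We must show that $G$ is left rigid. By Lemma \ref{lem: envelopes}(ii) we may pass to subgroups of finite index, so assume that $G=\pi_1X$ with $X$ compact and special. A separable quasiconvex subgroup of a torsion-free hyperbolic group is malnormal in some subgroup of finite index \cite[Theorem 9.3]{hruskawise}. After passing to a regular finite cover, we may therefore assume that every hyperplane subgroup is malnormal. These properties are inherited by connected, locally convex subcomplexes of $X$, and we argue by induction on the number of cubes. There is nothing to prove if $X$ is a point.

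Otherwise, cut $X$ along a hyperplane. This gives a one-edge splitting $\G$ of $G$ over a malnormal quasiconvex subgroup $C$. The vertex groups are virtual retracts of $G$, and they are left rigid by induction. Since the vertex and edge groups are separable, the Bass--Serre tree $T$ of $\G$ is a subtree of $T^\sharp$, and $G\backslash T=G^\sharp\backslash T^\sharp$. Let $\Lambda$ be an envelope of $G$. Note that $\Lambda$ is torsion-free.

We first show that $\Lambda\leq G^\sharp$. Take $U_n$, $G_n$ and $C_n$ as in Lemma \ref{lem: filling}, with $n$ large. The kernel of $G\to G_n$ is generated by elliptic elements, so the quotient of $T$ by it is a tree. Thus $G_n$ splits over $C_n$, and its vertex groups are the images of those of $\G$. By Lemma \ref{lem: envelopes}(i) and Lemma \ref{lem: finite edges}, the map $\wh G\to\wh{G_n}$ restricts to a homomorphism
\[
\phi_n:\Lambda\to G_n^\sharp\,.
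\]
The edges of the Bass--Serre tree of $G_n^\sharp$ are the cosets of $C_n$. By Lemma \ref{lem: filling}, no non-trivial element fixes two of them. The kernel of $\wh G\to\wh{G_n}$ lies in $\ol{U_n}$, and $T$ maps equivariantly and simplicially to this tree, so Proposition \ref{prop: bounded} applies. The set $S$ maps onto the corresponding subset of $\wh{G_n}$. Hence, for each $\lambda\in\Lambda$, there is an $m$ such that $\lambda\in S^m\ol{U_n}$ for all large $n$, and so $\lambda\in S^m\subseteq G^\sharp$.

Thus $\Lambda$ acts on $T^\sharp$. By Lemma \ref{lem: envelopes}(iii), applied to the vertex groups,
\begin{equation}\label{eq: stabilisers}
\mathrm{Stab}_\Lambda(v)=\mathrm{Stab}_G(v)\qquad\text{for every vertex $v$ of $T$}\,.
\end{equation}

We claim next that any edge of $T^\sharp$ fixed by a non-trivial element $g\in G$ lies in $T$. Note first that $\ol C$ is malnormal in $\wh G$ (cf.\ \cite{wz}). Indeed, if $\ol C\cap x\ol Cx^{-1}\neq1$, then Lemma \ref{lem: filling} shows that $x\in\ol C\,\ol{U_n}$ for all large $n$, so $x\in\ol C$. Now suppose that $g=xcx^{-1}$ with $c\in\ol C$ and $x\in\wh G$. We need to show that $x\in G\ol C$, and we use a retraction argument familiar from the study of conjugacy separability (cf.\ \cite{rz}). Let $r:G_0\to C$ be a retraction from a subgroup of finite index. Conjugating $g$ by an element of $G$, we may assume that $x\in\ol{G_0}$, and then $g\in G_0$. The element
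\[
r(g)=\hat r(x)\,c\,\hat r(x)^{-1}\in C
\]
is conjugate to $g$ in $\wh G$. Since $G$ is conjugacy separable, $r(g)=b^{-1}gb$ for some $b\in G$. So $b^{-1}x$ conjugates $c\neq 1$ into $\ol C$, and malnormality gives $x\in b\ol C$. This proves the claim.

Finally, fix a vertex $o$ of $T$, and suppose that there is some $\lambda\in\Lambda\smallsetminus G$. If $\lambda o$ were in $T$, it would equal $go$ for some $g\in G$, and \eqref{eq: stabilisers} would give $\lambda\in G$. So $\lambda o\notin T$. Let $e$ be the first edge on the shortest path from $T$ to $\lambda o$, and let $v\in T$ be its initial vertex. The stabiliser of $e$ in $\Lambda$ is contained in $G$ by \eqref{eq: stabilisers}, and is therefore trivial by the claim. Moreover, no $\Lambda$-translate of $e$ lies in $T$. Indeed, if $\mu e\subseteq T$ then $\mu v\in T$, so $\mu\in G$ as above, and then $e\subseteq T$.

Collapse every edge of $T^\sharp$ outside the orbit $\Lambda e$. We obtain an action of $\Lambda$ on a tree with trivial edge stabilisers. The subtree $T$ collapses to a vertex, which is fixed by $G$ and moved by $\lambda$. The stabiliser of this vertex is a proper free factor of $\Lambda$ containing $G$, which contradicts Lemma \ref{lem: no splitting}(i). Therefore $\Lambda=G$.
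\end{proof}

The theorem also constrains the pairs that do exist. Call two groups \emph{Grothendieck equivalent} if they are joined by a finite chain of Grothendieck pairs, with inclusions in either direction. The examples of \cite{pt} show that a product of free groups can be Grothendieck equivalent to a proper subgroup. Such a product is always the largest member of its class.

\begin{corollary}\label{cor: equivalence}
Let $G$ be a direct product of finitely many cubulated hyperbolic groups. Then $G$ is left rigid, and every group Grothendieck equivalent to $G$ is isomorphic to the smaller group of a Grothendieck pair $P\leq G$. In particular, two such products are Grothendieck equivalent only if they are isomorphic.
\end{corollary}
\begin{proof}
By Theorem \ref{thm: main} and Lemma \ref{lem: envelopes}(i), an envelope of $G$ projects into each direct factor of $G$, so it equals $G$. Now suppose that $f:P\to G$ induces an isomorphism of profinite completions. If $P'\leq P$ is a Grothendieck pair, then the restriction of $f$ to $P'$ has the same property. If $P\leq P'$ is a Grothendieck pair, then $\hat f(P')\leq G$ by Lemma \ref{lem: envelopes}(i), and $\hat f|_{P'}$ again has the same property. The second assertion follows by induction along a chain, and the third follows from the first two.
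\end{proof}

There is a parallel circle of questions about equations. A \emph{system of equations} over $G$ is a subset $W$ of the free product $G*F(x_1,\ldots,x_m)$. Given a homomorphism $\rho:G\to Q$, a \emph{solution in $Q$} is an extension of $\rho$ over the free product that kills $W$.

\begin{question}\label{qu: equations}
When does a system of equations that can be solved in finite groups have a solution in $G$?
\end{question}

Existence of solutions in finite groups is not enough. Coulbois and Khelif found an equation over a free group that can be solved in every finite quotient, but not in the group itself \cite{ck}. Theorem \ref{thm: main} shows that existence together with uniqueness is enough. For free groups, this is a reformulation of Jaikin-Zapirain's theorem.

\begin{corollary}\label{cor: equations}
Let $W$ be a system of equations over a cubulated hyperbolic group $G$. Suppose that, for every homomorphism from $G$ to a finite group $Q$, the system has exactly one solution in $Q$. Then it has exactly one solution in $G$.
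\end{corollary}
\begin{proof}
Let $L=(G*F(x_1,\ldots,x_m))/\ncl{W}$. The hypothesis says that restriction $\mathrm{Hom}(L,Q)\to\mathrm{Hom}(G,Q)$ is a bijection for every finite group $Q$, so $\wh G\to\wh L$ is an isomorphism. The image of $L$ in $\wh L=\wh G$ is then an envelope of $G$, and equals $G$ by Theorem \ref{thm: main}. The images of the $x_i$ form a solution in $G$. It is unique because $G$ is residually finite.
\end{proof}

\begin{remark}
By the same proofs, both corollaries hold for all finite direct products of cubulated hyperbolic groups. They do not pass to finitely generated subgroups of such products. If $P\leq\Lambda$ is one of the proper pairs of \cite{pt}, then a presentation of $\Lambda$ relative to $P$ is a system of equations over $P$ with exactly one solution in every finite group and no solution in $P$.
\end{remark}

\begin{remark}
Hyperbolicity was used to find a malnormal hierarchy and to fill its edge groups. We do not know whether every right-angled Artin group is left rigid. By Lemma \ref{lem: envelopes}, a positive answer would extend Theorem \ref{thm: main} to all virtually special groups, since each has a finite-index subgroup that is a virtual retract of a right-angled Artin group \cite{hw}.
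\end{remark}

\end{document}
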